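\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bg}{\bar{g}}

\begin{document}
\title[Codimension four at the critical exponent]{Codimension four regularity at the critical Ricci exponent, and obstruction-flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a Gromov-Hausdorff limit of $n$-manifolds with bounded volume, Sobolev constant and $L^{n/2}$-norm of the Ricci tensor is a manifold outside a closed set of Hausdorff dimension at most $n-4$. This extends the Cheeger-Naber theorem to the scale-invariant exponent. If the metrics are obstruction-flat with constant scalar curvature, or solve any system in a large elliptic class, then the convergence is smooth outside this set. No bound on the Weyl tensor is assumed. The main step is an $\epsilon$-regularity theorem, which has to be proved without a monotone volume ratio.
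\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Our results are stated in terms of the following notions. Throughout, $n\ge 4$.

\begin{definition}
An open subset $U$ of $(M^n,g)$ has \emph{Sobolev constant at most} $C_S$ if
\begin{align}\label{sob}
\|v\|^2_{L^{2n/(n-2)}}\le C_S\int|dv|^2\quad\text{for all } v\in C_c^\infty(U).
\end{align}
A metric ball $B(x,r)$ is \emph{$\delta$-flat} if its pointed Gromov-Hausdorff distance to a ball of radius $r$ in $\R^n$ is less than $\delta r$. The \emph{flatness radius} $r_\delta(x)$ is the supremum of the $r\le1/4$ such that $B(y,s)$ is $\delta$-flat for all $y\in B(x,r)$ and $s\le r$. It is a $1$-Lipschitz function.
\end{definition}

Noncollapsed Einstein metrics with a bound on $\int|Rm|^{n/2}$ can degenerate only to orbifolds with isolated singularities \cite{An1,BKN,T}. Tian-Viaclovsky \cite{TV1,TV2} and Anderson \cite{An3} extended this theory to Bach-flat metrics in dimension four, and Chen-Weber \cite{CW} to extremal K\"ahler metrics. For these equations there is no pointwise bound on the Ricci tensor. Ache-Viaclovsky \cite{AV} proved the optimal decay of ALE ends, and the removability of $C^0$-orbifold points, for constant scalar curvature solutions of the systems
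\begin{align}\label{sys}
\Delta^kRic=\sum_{j=2}^{k+1}\ \sum_{\alpha_1+\dots+\alpha_j=2(k+1)-2j}\nabla^{\alpha_1}Rm*\dots*\nabla^{\alpha_j}Rm .
\end{align}
We fix one such system, with any $k\ge1$, and call its solutions \emph{critical metrics}. A constant scalar curvature metric solves a system of this form if it is K\"ahler, has harmonic curvature, or is Bach-flat, obstruction-flat \cite{FG} or extended obstruction-flat \cite{Gr}; see \cite[Sections 1 and 7]{AV}.

For $n>4$, a bound on $\int|Rm|^{n/2}$ is very restrictive. It excludes even the product of a degenerating Kummer surface with a flat torus. Under a pointwise bound on $|Ric|$, Cheeger-Naber \cite{CN} showed that no assumption on $Rm$ is needed: noncollapsed limits are manifolds outside a closed set of codimension four, and $Rm$ is bounded in $L^q$ for $q<2$. Jiang-Naber \cite{JN} reached $q=2$. Much of the underlying theory of Cheeger-Colding \cite{CC1,CC2} has been extended to $L^p$ Ricci bounds with $p>n/2$ \cite{PW,TZ,Q} and to strong Kato bounds \cite{CMT1,CMT2}. In all of these settings the volume ratio is monotone up to an error which is summable over scales.

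\subsection{The compactness theorem}
We prove a codimension four theorem at the exponent $n/2$ itself. Its first part involves no equation.

\begin{theorem}\label{main}
Let $(M_i^n,g_i)$ be closed connected manifolds such that
\[
\Vol(M_i)\le\Lambda,\qquad\int_{M_i}|Ric|^{n/2}\le\Lambda,\qquad\|v\|^2_{L^{2n/(n-2)}}\le\Lambda\int_{M_i}(|dv|^2+v^2)
\]
for all smooth $v$. Then a subsequence converges in the Gromov-Hausdorff sense to a compact space $X$, and there is a closed set $\cS\subset X$ of Hausdorff dimension at most $n-4$ with the following properties.
\begin{enumerate}
\item $X\setminus\cS$ is a topological $n$-manifold, and it is dense unless $X$ is a point.
\item If the $g_i$ are critical metrics, then they converge smoothly on $X\setminus\cS$ to a critical metric.
\end{enumerate}
\end{theorem}

The Kummer example shows that $n-4$ is optimal.

\subsection{Local estimates}
Theorem \ref{main} is a consequence of the following a priori estimates.

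\begin{theorem}\label{local}
Given $n$, $C_S$, $\delta>0$ and $0<q<2$, there are $\epsilon,C>0$ with the following property. Suppose that $B(p,2)\subset(M^n,g)$ has compact closure and Sobolev constant at most $C_S$, and that $\|Ric\|_{L^{n/2}(B(p,2))}\le\epsilon$. Then:
\begin{enumerate}
\item $\int_{B(p,1)}r_\delta^{-2q}\le C$.
\item If $B(p,1)$ is $\epsilon$-flat, then $r_\delta(p)\ge1/C$.
\item If $g$ is critical, then $\int_{B(p,1)}|Rm|^q\le C$, and in the situation of {\em(2)} we have $|Rm|(p)\le C$. Here $\epsilon$ and $C$ also depend on the system.
\end{enumerate}
\end{theorem}

These in turn come from a description of the blow-up limits.

\begin{theorem}\label{blow}
Let $R_i\to\infty$. Suppose that $B(p_i,R_i)\subset(M_i^n,g_i)$ has compact closure and Sobolev constant at most $C_S$, and that $\|Ric\|_{L^{n/2}(B(p_i,R_i))}\to0$. Then a subsequence of $(M_i,g_i,dv_{g_i},p_i)$ converges to an $\mathrm{RCD}(0,n)$ space $(Y,d,\cH^n,p)$, which is a smooth Ricci-flat manifold outside a closed set $\cS(Y)$ of Hausdorff dimension at most $n-4$. If $x_i\to x\notin\cS(Y)$, then $\liminf r_\delta(x_i)>0$ for every $\delta>0$.
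\end{theorem}

As an application, the coordinates at infinity which are assumed in \cite{AV} can be obtained from metric information.

\begin{corollary}\label{ale}
Let $(M^n,g)$ be a complete scalar-flat solution of \eqref{sys} with $k\le\frac n2-1$, with finite Sobolev constant and $Ric\in L^{n/2}$. Suppose that $(M,r^{-2}g,p)$ converges in the Gromov-Hausdorff sense to $\R^n/\Gamma$ as $r\to\infty$, where $\Gamma\subset SO(n)$ is finite and acts freely on the sphere. Then $g$ is ALE of order $n-2k$.
\end{corollary}

\subsection{The method}
The difficulty at the exponent $n/2$ can be seen in the metric $dr^2+a^2r^2g_{S^{n-1}}$, where $a$ rises slowly from $1/2$ to $1$ as $\log r$ crosses an interval of length $T$, and the tip is rounded off. The negative part of its Ricci tensor satisfies $\int|Ric_-|^{n/2}\le CT^{1-n/2}$, and its Sobolev constant is bounded. So the errors in the Bishop-Gromov inequality can add up, and no argument which uses only the lower Ricci bound can prove Theorem \ref{local}(2).

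In Section \ref{tc} we make a conformal change $e^{2w}g$ which has nonnegative Bakry-\'Emery curvature. This device is taken from Carron-Mondello-Tewodrose \cite{CMT2}, and rests on a formula of Sturm \cite{St}. In \cite{CMT2} the function $w$ is bounded, whereas here it is only small in BMO. It gives control over any fixed range of scales.

The upper Ricci bound enters in Sections \ref{hm} and \ref{flat}. On a region which is almost flat at all scales, we show that the Christoffel symbols in harmonic coordinates satisfy a Hardy-type inequality which improves itself. For this we use an inequality of Maz'ya-Verbitsky \cite{MV}, proved in our setting in the Appendix. It follows that limits of such regions are smooth and Ricci-flat.

In Section \ref{eps} we prove $\epsilon$-regularity and the absence of codimension two singularities together, at the smallest scale where $\epsilon$-regularity could fail. Arguments under an a priori assumption at smaller scales appear, for example, in \cite{An2,Ba}. The slicing argument is that of Cheeger-Naber \cite{CN}, with a weight which compensates for the unbounded conformal factor. Sections \ref{back} and \ref{crit} return to the original metric.

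\begin{remark}
We do not obtain the endpoint $q=2$, or an orbifold structure along $\cS$. We also do not examine the geometry at the points of $X$ where $(1+|Ric|^{n/2})dv$ concentrates. In particular, we make no claim that volume is not absorbed there.
\end{remark}

\section{A conformal change}\label{tc}
Let $(U^n,g)$ be connected, not necessarily complete, with Sobolev constant at most $C_S$. In particular $U$ is noncompact. Let $\theta>0$ be small, and let $w$ be a smooth function with
\begin{align}\label{super}
-\Delta_gw\ge|Ric_g|+\theta^{-1}|dw|_g^2 .
\end{align}
Such functions will be constructed in Section \ref{back}. We put
\[
\bg=e^{2w}g,\qquad m=e^{2w}dv_g,\qquad L=e^{-2w}\Delta_g,\qquad\rho=-Lw .
\]
Then $L$ is the Laplacian of the weighted manifold $(U,\bg,m)$, whose Dirichlet integral equals that of $g$. \emph{Until Section \ref{back}, balls, distances and gradients refer to $\bg$, and integrals to $m$.} We write $F_{x,r}$ for the mean of $F$ over $B(x,r)$. Constants depend on $n$ and $C_S$, and on further parameters only as indicated.

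\subsection{Estimates for the conformal factor}
By \cite[Lemma 2.2]{CMT2}, for any smooth $w$ and any $c>n-2$, the Bakry-\'Emery tensor of dimension $N=n+(n-2)^2/(c-n+2)$ satisfies
\begin{align}\label{BE}
Ric_N\ge e^{-2w}\big(-\Delta_gw-c|dw|_g^2-|Ric_g|\big)\,\bg .
\end{align}
So \eqref{super} gives $Ric_N\ge0$ with $N=n+C\theta$. On any ball whose tenfold dilate has compact closure we therefore have the usual tools, with constants depending only on $n$ (see \cite{BQ,Li,HK}). These are volume doubling, the Poincar\'e, Friedrichs, local Sobolev and John-Nirenberg inequalities, the mean value inequality for subharmonic functions, and the Cheng-Yau estimate. If $h$ is harmonic then $|\nabla h|^2$ is subharmonic. There are cutoff functions with $|\nabla\chi|^2+|L\chi|\le Cr^{-2}$, by the construction of \cite[Theorem 6.33]{CC1}.

Our hypotheses are unchanged if $g$ is scaled, or if a constant is added to $w$. Using both operations, any ball can be \emph{normalized} so that $r=1$ and $w_{x,1}=0$.

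\begin{lemma}\label{west}
For compactly supported $v$ we have
\begin{align}\label{rho}
\int\rho v^2\le4\theta\int|\nabla v|^2 .
\end{align}
If $B(x,50r)$ has compact closure, then
\begin{gather}
r^2\rho_{x,r}\le C\theta,\qquad r^2(|\nabla w|^2)_{x,r}\le C\theta^2,\qquad\big(e^{|w-w_{x,r}|/C\theta}\big)_{x,r}\le C,\label{bmo}\\
w\ge w_{x,r}-C\theta\ \text{ on }B(x,r),\qquad r^n\le Ce^{(n-2)w_{x,r}}\,m(B(x,r)).\label{low}
\end{gather}
\end{lemma}

\begin{proof}
Since $|\nabla w|^2\le\theta\rho$,
\[
\int\rho v^2=2\int v\langle\nabla v,\nabla w\rangle\le\frac12\int\rho v^2+2\theta\int|\nabla v|^2 .
\]
This is \eqref{rho}. Taking $v$ to be a cutoff gives the first two estimates in \eqref{bmo}, and the third follows from the Poincar\'e and John-Nirenberg inequalities. The mean value inequality for $(w_{x,r}-w)_+$ gives the first part of \eqref{low}. For the second, normalize $B=B(x,r)$. Then $\Vol_g(B)\ge m(B)$ by Jensen's inequality, and \eqref{sob} applied to a cutoff gives $m(B)^{(n-2)/n}\le Cm(B)$.
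\end{proof}

\begin{definition}
We call $B(x,r)$ a \emph{$\theta$-ball} if \eqref{super} holds and $B(x,r/\theta)$ has compact closure in $U$. A \emph{normalized sequence} is a sequence $(U_i,g_i,w_i,p_i)$ in which $B(p_i,1)$ is a normalized $\theta_i$-ball and $\theta_i\to0$.
\end{definition}

Note that \eqref{super} persists when $\theta$ is increased. So in a normalized sequence, balls of bounded radius at bounded distance from $p_i$ are $o(1)$-balls. For all $a$ and $R$,
\begin{align}\label{small}
\big(|e^{aw_i}-1|+\rho_ie^{aw_i}\big)_{p_i,R}\to0 .
\end{align}
The first term is handled by \eqref{bmo}. For the second, put $v=e^{aw/2}\chi$ in \eqref{rho} and absorb the term containing $|\nabla w|^2$.

\subsection{Limits}\label{lim}
Near a normalized $\theta$-ball we may assume that the weighted manifold is complete, with $Ric_{n+C\theta}\ge-C\theta$. Indeed, take a cutoff $\chi$ at a scale comparable to $1/\theta$, and replace $w$ by $w-\log\chi$ on $\{\chi>0\}$. The metric $\chi^{-2}\bg$ is complete. With $c=1/(2\theta)$, the lower bound in \eqref{BE} is at least $\chi L\chi-(1+2c)|\nabla\chi|^2\ge-C\theta$.

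Hence, after dividing $m_i$ by $m_i(B(p_i,1))$, a normalized sequence subconverges to an $\mathrm{RCD}(0,n)$ space $(Y,d,m,p)$ \cite{GMS}. If $m_i(B(p_i,1))$ is bounded we do not divide. In that case $m_i$, $dv_{g_i}$ and $dv_{\bg_i}$ all converge to $m$, and $m(B(y,r))\ge r^n/C$ for all $y$ and $r$. We pass to subsequences without comment, and we use the following facts.

\begin{enumerate}
\item[(R1)] If $\lim_{r\to0}r^{-n}m(B(y,r))$ is finite on a set of positive measure, or if $Y$ contains a Euclidean $n$-ball, then $m$ is a multiple of $\cH^n$ \cite{BGHZ}.
\item[(R2)] Suppose $m=\cH^n$. Then $m(B(y,r))/(\omega_nr^n)$ is nonincreasing and at most $1$, and volumes of balls are continuous under Gromov-Hausdorff convergence. A ball of almost maximal volume is almost flat at half the radius. Tangent cones are metric cones. The set of points at which no tangent cone splits off $\R^{j+1}$ has dimension at most $j$ \cite{DG}.
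\item[(R3)] Uniformly Lipschitz harmonic functions subconverge to harmonic functions, and the inner products of their gradients converge strongly in $L^1_{loc}$. Every harmonic function on a ball in $Y$ arises in this way on smaller balls \cite{AH}.
\item[(R4)] A harmonic map $Y\to\R^j$ whose components have orthonormal gradients is the projection in a splitting $Y=\R^j\times Y'$ \cite[Lemma 1.21]{ABS}.
\end{enumerate}

\section{Harmonic maps to Euclidean space}\label{hm}
Let $u=(u^1,\dots,u^j)$ be harmonic, with $j\le n$, and put $\xi^a=e^{-w}du^a$. We regard $\xi^a$ as a section of $T^*U$, with the norm and connection of $g$, over the base $(U,\bg,m)$. Thus only the differentiating index of $\nabla\xi^a$ is measured with $\bg$. Define
\[
G^{ab}=\langle\xi^a,\xi^b\rangle_g=\langle\nabla u^a,\nabla u^b\rangle,\qquad f_\ell=|\xi^1\wedge\dots\wedge\xi^\ell|_g=\big(\det(G^{ab})_{a,b\le\ell}\big)^{1/2}.
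\]
The Bochner formula for $g$ gives
\[
\Delta_g\xi^a=Ric(\xi^a)-2\nabla_{\mathrm{grad}_gw}\,\xi^a-(\Delta_gw+|dw|_g^2)\xi^a,
\]
so $|L\xi^a|\le C\rho|\xi^a|+2\rho^{1/2}|\nabla\xi^a|$. Where $|G|\le K$ we obtain, with $C=C(K)$,
\begin{align}
|LG^{ab}-2\langle\nabla\xi^a,\nabla\xi^b\rangle|&\le C(\rho+\rho^{1/2}|\nabla\xi|),\label{b1}\\
LG^{aa}&\ge|\nabla\xi^a|^2-C\rho,\label{b2}\\
Lf_\ell&\ge-C(|\nabla\xi|^2+\rho).\label{b3}
\end{align}
The last line is Kato's inequality, and it shows that $Lf_\ell$ is a signed measure. If $|G|\le K$ on $B(x,3r/4)$, testing \eqref{b2} with a cutoff gives
\begin{align}\label{hess}
r^2(|\nabla\xi^a|^2)_{x,r/2}\le C|G^{aa}-1|_{x,r}+C\theta .
\end{align}
This applies when $G_{x,r}$ is bounded, since $\mathrm{tr}\,G$ is subharmonic.

We measure the failure of $u$ to be affine by
\[
\beta(x,r)=\big|G_{x,r}^{-1/2}\,G\,G_{x,r}^{-1/2}-I\big|_{x,r},
\]
with $\beta=\infty$ if $G_{x,r}$ is singular. This number is unchanged when $u$ is composed with an invertible linear map. If $\beta=\beta(x,r)$ is small and $r/2\le s\le r$, then by doubling
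\begin{align}\label{drift}
(1-C\beta)G_{x,r}\le G_{x,s}\le(1+C\beta)G_{x,r},\qquad\beta(x,s)\le C\beta .
\end{align}
The next lemma adapts the transformation theorems of \cite{CJN} and \cite{CN}.

\begin{lemma}\label{trans}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $u$ be harmonic on a $\delta$-ball $B(x,r)$, with $\beta(x,r)\le\delta$, and let $0<r'<r$. Assume one of the following.
\begin{enumerate}
\item[(a)] $B(x,s)$ is $\delta$-flat for all $s\in[r',r]$.
\item[(b)] $s^2\int_{B(x,s)}|Lf_\ell|\le\delta\int_{B(x,s)}f_\ell$ for all $\ell$ and all $s\in[r',r]$.
\end{enumerate}
Then $\beta(x,s)\le\eta$ for all $s\in[r',r]$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Take counterexamples with $\delta_i\to0$, and let $s_i$ be the largest radius at which $\beta=\eta$. By \eqref{drift}, $s_i/r_i\to0$. Normalize $B(x_i,s_i)$, and compose $u_i$ with a lower triangular matrix so that $G_{x_i,1}=I$. This multiplies each $f_\ell$ by a constant, so it preserves (b). By \eqref{drift}, for each $R\ge1$ and large $i$,
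\begin{align}\label{growth}
|G|\le CR^{1/2}\quad\text{on }B(x_i,R).
\end{align}
We divide the measure by $m_i(B(x_i,1))$ and show that $G\to I$ in $L^1_{loc}$, which contradicts $\beta(x_i,1)=\eta$. In case (a) the limit space is $\R^n$, the limit map is affine by \eqref{growth}, and (R3) finishes the proof.

For case (b) we use the following observation. Let $F_i$ be Lipschitz and locally uniformly bounded, with $\int_{B(x_i,R)}|LF_i|\to0$ for each $R$. If $F_i\ge0$, or if $F_i$ satisfies the bound in \eqref{growth}, then $F_i$ subconverges in $L^1_{loc}$ to a constant. Indeed, the harmonic replacement $h_i$ of $F_i$ on $B(x_i,R)$ satisfies
\[
\int|\nabla(F_i-h_i)|^2\le2\sup|F_i|\int|LF_i|\to0 .
\]
On any fixed ball, the Cheng-Yau estimate gives $|\nabla h_i|\le CR^{-1/2}$ when $R$, and then $i$, are large.

Thus each $f_\ell$ converges to a constant. Suppose inductively that $G^{ab}\to\delta^{ab}$ for $a,b<\ell$. By \eqref{hess}, $\nabla\xi^a\to0$ in $L^2_{loc}$ for $a<\ell$, while $\nabla\xi$ is bounded in $L^2_{loc}$. By \eqref{b1}, $LG^{a\ell}\to0$ in $L^1_{loc}$. So $G^{a\ell}$ converges to a constant, which is $0$ by the normalization. It follows that $G^{\ell\ell}-f_\ell^2\to0$. Hence $G^{\ell\ell}$ converges to a constant, which is $1$.
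\end{proof}

\begin{corollary}\label{chart}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $B(x,4r)$ be a $\delta$-ball, and let $B(y,s)$ be $\delta$-flat for all $y\in B(x,r)$ and $s\le4r$. Then there is a harmonic map $u:B(x,2r)\to\R^n$ such that, for all $y\in B(x,r)$ and $s\le r$, we have $\beta(y,s)\le\eta$, and the map $G_{y,s}^{-1/2}u$ changes distances in $B(y,s/2)$ by at most $s/10$.
\end{corollary}

\begin{proof}
By compactness, (R1) and (R3), there is a harmonic $u$ for which $\beta(y,r)$ is as small as we wish on $B(x,r)$. Now apply Lemma \ref{trans}(a). After decreasing $\eta$ and $\delta$, the last assertion also follows by compactness, because a harmonic map of a Euclidean ball with $G\equiv I$ is an isometry.
\end{proof}

\section{The Ricci equation on almost flat regions}\label{flat}

\subsection{A self-improving inequality}
Now let $u$ have $n$ components. Where $du$ is invertible, put
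\[
E=\sum_{a,b}(G^{-1})_{ab}\langle\nabla\xi^a,\nabla\xi^b\rangle .
\]
This function is unchanged when $u$ is composed with an invertible linear map. Where $|G|\le C$ we have
\begin{align}
|\nabla G|^2&\le CE,\qquad|LG|\le C(E+\rho),\label{e1}\\
E&\le C(|\nabla G|^2+\rho)+4|G-I|^2E .\label{e2}
\end{align}
Here \eqref{e1} follows from \eqref{b1}, and \eqref{e2} is trivial where $|G-I|\ge1/2$. Elsewhere \eqref{e2} follows from the Koszul formula, which expresses the $g$-Hessians of the $u^a$ through the derivatives of $\langle du^a,du^b\rangle_g=e^{2w}G^{ab}$.

We say that $E$ has \emph{form bound} $\kappa$ on a ball $B$ if $\int Ev^2\le\kappa\int|\nabla v|^2$ for all $v\in W^{1,2}_0(B)$.

\begin{proposition}\label{form}
There are $\eta_0,c>0$ with the following property. Let $u$ be a harmonic map from a $\theta$-ball $B(x,2r)$ to $\R^n$, where $\theta\le\eta_0$. Suppose that $\beta(y,s)\le\eta_0$ for all $y\in B(x,r)$ and $s\le r$. Then $du$ is invertible on $B(x,r)$. Moreover, for $z\in B(x,r/2)$ and $t\le cr$, the function $E$ has form bound $C((t/r)^{3/2}+\theta)$ on $B(z,t)$.
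\end{proposition}

\begin{proof}
By \eqref{drift}, $G_{y,s}\ge\frac12(s/r)^{1/2}G_{y,r}$. If $du(y)$ were singular, then $G_{y,s}$ would have an eigenvalue of order $s^2$. So $du$ is invertible. Put
\[
\Theta(y,s)=s^2E_{y,s},\qquad S(y,s)=s^2\rho_{y,s}\le C\theta .
\]

\emph{Step 1.} Let $y\in B(x,r)$ and $s\le r$, and suppose that $E$ has form bound $\kappa_0\in[\theta,1]$ on $B=B(y,s)$. Let $B'=B(y,s/2)$, and arrange that $G_{y,s/2}=I$. Then $|G|\le C$ on $B(y,3s/4)$. Apply the form bound to $\chi|G-I|$, where $\chi$ is a cutoff in $B'$. With \eqref{e2} and the Poincar\'e inequality, this gives for $\tau\le1/4$
\begin{align}\label{e3}
\int_{B(y,\tau s)}E\le C\int_{B(y,\tau s)}|\nabla G|^2+C\int_B\rho+C\kappa_0\int_{B'}|\nabla G|^2 .
\end{align}
Taking $\tau=1/4$ and using \eqref{hess}, we find
\begin{align}\label{start}
\Theta(y,s/4)\le C\eta_0 .
\end{align}

Next write $G=h+h'$ on $B'$, with $h$ harmonic and $h'\in W^{1,2}_0(B')$. By \eqref{e1}, \eqref{rho} and the form bound,
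\[
\int|\nabla h'|^2\le C\int(E+\rho)|h'|\le C\Big(\int_B(E+\rho)\Big)^{1/2}\Big(\kappa_0\int|\nabla h'|^2\Big)^{1/2}.
\]
Also $|\nabla h|^2\le CE_{y,s}$ on $B(y,s/4)$. So \eqref{e3} gives
\[
\Theta(y,\tau s)\le\big(C\tau^2+C(\tau)\kappa_0\big)\Theta(y,s)+C(\tau)S(y,s).
\]
We now fix a power $\tau$ of $1/2$, and then $\kappa_0$, so that the coefficient of $\Theta(y,s)$ is at most $\tau^{3/2}$. The form bound passes to smaller balls, so we can iterate. If $t_0\le s$ and $t_j=2^{-j}t_0$, then
\begin{align}\label{iter}
\Theta(y,t_j)\le C(t_j/t_0)^{3/2}\Theta(y,t_0)+C\sum_{l\le j}(t_j/t_l)^{3/2}S(y,t_l).
\end{align}

\emph{Step 2.} Suppose that $E$ has form bound $\kappa_0$ on $B(z,2s)\subset B(x,r)$, and let $t\le s/16$. We claim that $E$ has form bound $C\kappa$ on $B(z,t)$, where
\[
\kappa=\eta_0(t/s)^{3/2}+\theta .
\]
Put $t_j=2^{2-j}t$ and $\cI F(y)=\sum_{j\ge0}t_jF_{y,t_j}$. For $y\in B(z,t)$, the estimates \eqref{start} and \eqref{iter} give $\Theta(y,4t)\le C\kappa$. Now use \eqref{iter} with $t_0=4t$, divide by $t_j$, and sum over $j$. Since $3/2>1$, we obtain
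\[
\cI E(y)\le C\kappa/t+C\,\cI\rho(y).
\]
For $v$ supported in $B(z,t)$, Lemma \ref{MV} and the Friedrichs inequality then give
\[
\int Ev^2\le C\int|v||\nabla v|\,\cI E\le C\kappa\int|\nabla v|^2 .
\]

\emph{Step 3.} For $z\in B(x,3r/4)$ put $D(z)=3r/4-d(x,z)$. Call $\lambda$ good if $E$ has form bound $\kappa_1$ on every ball $B(z,\lambda D(z))$, where $\kappa_1$ is chosen below. Since $E$ is bounded on $B(x,3r/4)$, all sufficiently small $\lambda$ are good.

Suppose that $\lambda\le1/200$ is good. By a partition of unity and the Friedrichs inequality, $E$ has form bound $C_1\kappa_1$ on $B(z,64\lambda D(z))$, with $C_1=C_1(n)$. We take $\kappa_1=\kappa_0/C_1$. Step 2 then gives the form bound $C\eta_0$ on $B(z,2\lambda D(z))$. If $\eta_0$ is small, this means that $2\lambda$ is good. Hence $1/200$ is good, and one more application of Step 2 proves the proposition.
\end{proof}

\subsection{Smoothness of the limit}
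Let $\delta_*$ be the constant given by Corollary \ref{chart} for $\eta=\eta_0$.

\begin{proposition}\label{smooth}
Let $(Y,d,m)$ be the limit of a normalized sequence with $m_i(B(p_i,1))$ bounded. Let $x_i\to x$ and $r>0$, and suppose that $B(y,s)$ is $\delta_*$-flat for all $y\in B(x_i,r)$ and $s\le4r$. Then a neighborhood $V$ of $x$ is a smooth Ricci-flat manifold, and $m=\cH^n$ on $V$. Moreover, there are open embeddings $\Phi_i:V\to U_i$ which converge to the identity and whose images contain balls of a fixed radius about $x_i$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $r$. Take $u_i$ from Corollary \ref{chart}, with $u_i(x_i)=0$ and $G_{x_i,r}=I$. By that corollary and \eqref{drift},
\[
C^{-1}d(y,y')^{5/4}\le|u_i(y)-u_i(y')|\le Cd(y,y')\quad\text{on }B(x_i,r/6).
\]
So $u_i$ maps this ball diffeomorphically onto a set which contains a fixed ball $D\subset\R^n$ about $0$. The limit $u$ is a homeomorphism from a neighborhood $V$ of $x$ onto $D$, and we put $\Phi_i=u_i^{-1}\circ u$. We shrink $D$ when necessary.

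Testing the form bound of Proposition \ref{form} with a cutoff gives $t^2E_{z,t}\le C(t^{3/2}+o(1))$ for small $t$. Hence $\beta(z,t)\le Ct^{3/4}$ in the limit. By \eqref{drift}, the limit $G$ of $G_i$ is H\"older continuous and positive definite. By (R3) and (R4), any blow-up of $u$ along points tending to $y\in V$ becomes an isometry onto $\R^n$ after composition with $G(y)^{-1/2}$. So $u$ preserves the lengths of curves, if $D$ carries the Riemannian metric whose inverse matrix is $\gamma=G\circ u^{-1}$. Letting $i\to\infty$ in $u_i^*dx=(\det G_i)^{1/2}dv_{\bg_i}$ shows that $m=\cH^n$ on $V$.

It remains to pass to the limit in the Ricci equation. We identify $u_i^{-1}(D)$ with $D$. The inverse matrix of $g_i$ is then $\gamma_i=e^{2w_i}G_i$, and $\gamma_i\to\gamma$ in Lebesgue measure. We claim that
\begin{align}\label{nodefect}
\int_D(E_i+\rho_i)\min(|\gamma_i-\gamma|,1)\,dm_i\to0 .
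\end{align}
The total mass of $E_i$ is bounded, and that of $\rho_i$ tends to zero. The form bound and \eqref{bmo} give $\int E_iw_i^2\to0$. The form bound also gives
\[
\int_{B(z,t/2)}E_i\,|G_i-(G_i)_{z,t}|^2\le C(t^{3/2}+o(1))\int_{B(z,t)}|\nabla G_i|^2 .
\]
On this ball $|(G_i)_{z,t}-\gamma|\le Ct^{3/4}+o(1)$. Summing over a cover of bounded overlap, we get $\limsup\int E_i|G_i-\gamma|^2\le Ct^{3/2}$ for every small $t$. This proves \eqref{nodefect}.

In the harmonic coordinates $u_i$ we have
\begin{align}\label{ricci}
\Delta_{g_i}\gamma_i^{ab}=Q^{ab}(\gamma_i,\partial\gamma_i)+2Ric^{ab},
\end{align}
where $Q$ is universal and quadratic in $\partial\gamma_i$. Let $\Psi$ be a smooth matrix-valued function with compact support in the positive definite matrices, equal to the identity map near $\gamma(\overline D)$. Put $v_i=\Psi(\gamma_i)$. Then, with Euclidean derivatives,
\[
\partial_a(A_i^{ab}\partial_bv_i)=F_i,\qquad(|F_i|+|\partial v_i|^2)\,dx\le C(E_i+\rho_i)\,dm_i .
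\]
Here $A_i=(\det\gamma_i)^{-1/2}\gamma_i$ where $\gamma_i\in\mathrm{supp}\,\Psi$, and $A_i=I$ elsewhere. These coefficients are uniformly elliptic and converge in measure. Also $v_i\to\gamma$ weakly in $W^{1,2}$, and $\int|F_i||v_i-\gamma|\,dx\to0$ by \eqref{nodefect}. Testing the equation with $\chi(v_i-\gamma)$, for a cutoff $\chi$, shows that $v_i\to\gamma$ strongly in $W^{1,2}_{loc}$.

Fix a neighborhood of $\gamma(\overline D)$ on which $\Psi$ is the identity. By \eqref{nodefect}, the integral of $|F_i|$ over the set where $\gamma_i$ is outside this neighborhood tends to zero. On the complementary set \eqref{ricci} is an equation for $v_i$, in which the Ricci term tends to zero in $L^1$. So the limit metric satisfies $\Delta\gamma=Q(\gamma,\partial\gamma)$ weakly. The harmonic gauge condition is of first order, and it also passes to the limit. A H\"older continuous $W^{1,2}$ solution of this diagonal system is smooth \cite[Chapter VI]{Gi}, and the system then says that $Ric=0$.
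\end{proof}

\section{$\epsilon$-regularity and the singular set}\label{eps}
Let $0<\delta<\delta_1\le\delta_*$. We say that a ball $B(x,r)$ is \emph{tame} if
\begin{enumerate}
\item[(T1)] $\Vol_{\bg}B(x,r)\le2\omega_nr^n$, and
\item[(T2)] if $B(x,r)$ is $\delta$-flat, then $B(y,s)$ is $\delta_1$-flat for all $y\in B(x,r/2)$ and $s\le r/4$.
\end{enumerate}
We will show that, for suitable $\delta$ and $\theta$, every $\theta$-ball is tame. Call a normalized sequence \emph{tame} if, for some $R_i\to\infty$, all balls of radius at most $1/2$ with center in $B(p_i,R_i)$ are tame. Blow-ups of tame sequences are tame. By a diagonal argument, tangent cones of limits of tame sequences are again such limits.

Let $Y$ be the limit of a tame sequence. By (T1) and doubling, $m_i(B(p_i,1))$ is bounded, and $m$ is a multiple of $\cH^n$ by (R1). Call $y\in Y$ \emph{regular} if $\R^n$ is a tangent cone at $y$, and let $\cS(Y)$ be the set of the other points. By (T2), Proposition \ref{smooth} applies at every regular point. So $m=\cH^n$, the set $\cS(Y)$ is closed, and its complement is smooth and Ricci-flat.

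\subsection{Codimension two}

\begin{proposition}\label{two}
The product of $\R^{n-2}$ with a flat cone of angle less than $2\pi$ is not the limit of a tame sequence.
\end{proposition}

\begin{proof}
Suppose that it is, with base point $p$ on the axis. By (R3) there are harmonic maps $u_i:B(p_i,10)\to\R^{n-2}$ which converge to the projection, with $|G|\le C$ and $G\to I$ in $L^1$.

\emph{Step 1.} We claim that
\begin{align}\label{nu}
\nu_i=\sum_\ell\int_{B(p_i,5)}e^{(n-2)w_i}|Lf_\ell|\to0 .
\end{align}
Let $\psi=e^{(n-2)w}\chi$, where $\chi$ is a cutoff equal to $1$ on $B(p_i,5)$. Then $|L\psi|\le Ce^{(n-2)w}(1+\rho)$. By \eqref{b2} and \eqref{b3},
\begin{align*}
\int\psi|\nabla\xi|^2&\le C\int|G-I||L\psi|+C\int\psi\rho,\\
\int\psi|Lf_\ell|&\le\int(f_\ell-1)L\psi+C\int\psi(|\nabla\xi|^2+\rho).
\end{align*}
The right-hand sides tend to zero by \eqref{small}.

\emph{Step 2.} Choose $\epsilon_i\to0$ with $\nu_i/\epsilon_i\to0$. Call $x\in B(p_i,3)$ bad if
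\begin{align}\label{bad}
s^2\int_{B(x,s)}|Lf_\ell|>\epsilon_i\int_{B(x,s)}f_\ell
\end{align}
for some $\ell$ and some $s\le1$. We claim that the image of the bad set under $u_i$ has Lebesgue measure tending to zero.

For a bad point $x$, choose $\ell$ and $s$ in \eqref{bad} with $s$ more than half of the supremum of all such radii. These radii tend to zero uniformly. By Lemma \ref{trans}(b) and \eqref{drift}, $\beta(x,t)=o(1)$ for $s\le t\le1$. The map $G_{x,s}^{-1/2}u_i$ is therefore $C$-Lipschitz on $B(x,5s)$. Since $G$ is bounded, $\det G_{x,s}$ is at most a constant times its leading $\ell\times\ell$ minor. Hence
\[
|u_i(B(x,5s))|\le Cs^{n-2}(\det G_{x,s})^{1/2}\le Cs^{n-2}(f_\ell)_{x,s}.
\]
By \eqref{low} and \eqref{bad}, this is at most
\[
Ce^{(n-2)w_{x,s}}s^{-2}\int_{B(x,s)}f_\ell\le C\epsilon_i^{-1}\int_{B(x,s)}e^{(n-2)w}|Lf_\ell| .
\]
The claim follows from the Vitali covering lemma and \eqref{nu}.

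Every ball about $p$ contains a regular point. Near such a point $u_i\circ\Phi_i$ converges uniformly to the projection, so by Brouwer's theorem its image contains a fixed open set. We can therefore choose $x_i\to p$ such that the slice $\Sigma_i=B(p_i,3)\cap u_i^{-1}(u_i(x_i))$ contains no bad point. By Lemma \ref{trans}(b),
\begin{align}\label{slice}
\sup\{\beta(x,s):x\in\Sigma_i,\ s\le1\}\to0 .
\end{align}

\emph{Step 3.} Choose $\delta'\le\delta$ so that balls about $p$ are not $2\delta'$-flat. Let $\sigma(x)$ be the supremum of the $r\le1$ such that $B(x,s)$ is $\delta'$-flat for all $s\le r$. Then $\sigma(x_i)\to0$. Put $A_i=\sigma(x_i)^{-1/2}$. If a point of $\Sigma_i\cap B(x_i,A_i\sigma(x_i))$ has $\sigma<\sigma(x_i)/2$, replace $x_i$ by it, and repeat with the same $A_i$. The total displacement tends to zero, and $\sigma$ has a positive lower bound on compact subsets of $U_i$. So the process stops.

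Normalize $B(x_i,\sigma(x_i))$. We obtain a tame sequence. By \eqref{slice} and (R4), its limit is a product $Y'=\R^{n-2}\times Z$, and affine modifications $u_i'$ of $u_i$, vanishing on $\Sigma_i$, converge to the projection. The slices converge to a nonempty closed subset $\Sigma$ of $\{0\}\times Z$.

In the new scale, $\sigma\ge1/2$ on bounded parts of $\Sigma_i$. So by (T2), Proposition \ref{smooth} applies at each point of $\Sigma$. Near such a point, apply Brouwer's theorem to $u_i'\circ\Phi_i$ on small discs parallel to $\R^{n-2}$. This shows that $\Sigma$ is open in $\{0\}\times Z$. Hence $\Sigma=\{0\}\times Z$, and $Y'$ is smooth and Ricci-flat. The surface $Z$ is then flat. Since $Y'$ has Euclidean volume growth, $Y'=\R^n$. For large $i$, the balls $B(x_i,s)$ with $1/2\le s\le2$ are therefore $\delta'$-flat. This contradicts the choice of scale.
\end{proof}

\subsection{The $\epsilon$-regularity theorem}
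We use the following standard reduction. Let $Y$ be the limit of a tame sequence, and take a tangent cone at a point of $\cS(Y)$. If it has a singular point off its Euclidean factor, take a tangent cone there, and continue. We arrive at a limit of a tame sequence of the form
\begin{align}\label{cone}
\R^j\times C(Z)\ne\R^n,\qquad\text{with singular set }\R^j\times\{o\}.
\end{align}
Along the way, neither the dimension of the Euclidean factor nor the volume density decreases. If $j=n-1$ this is a half-space, and $j=n-2$ is excluded by Proposition \ref{two}. If $j\le n-3$, then $Z$ is a closed smooth manifold with $Ric=\dim Z-1$. Indeed, the linear coordinates and the squared radius have constant Laplacian, so they are smooth on the regular set.

There is $\epsilon_n\in(0,1/2)$ such that every cone \eqref{cone} has density at most $1-\epsilon_n$ at its vertex. For if the volume of $Z$ is close to that of the unit sphere, then $Z$ is smoothly close to the sphere \cite{An2}, and the round metric is isolated among Einstein metrics.

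\begin{theorem}\label{tame}
For every $\delta_1\le\delta_*$ there are $\delta,\theta>0$ such that every $\theta$-ball is tame.
\end{theorem}

\begin{proof}
By (R2) we can choose $\delta$ with the following property. If $(Y,d,\cH^n)$ is $\mathrm{RCD}(0,n)$ and $B(p,1)$ is $2\delta$-flat, then every ball $B(y,s)$ with $d(p,y)\le1/2$ and $s\le1/4$ is $\delta_1$-flat and has volume ratio greater than $1-\epsilon_n$.

Suppose that there are $\theta_i$-balls $B(x_i,r_i)$ which are not tame, with $\theta_i\to0$. If a ball of radius at most $r_i/2$ with center in $B(x_i,\theta_i^{-1/2}r_i)$ is not tame, pass to that ball, and repeat. The centers stay in a compact subset of $U_i$, where all sufficiently small balls are tame. So the process stops. After normalizing, we have a tame sequence in which $B(p_i,1)$ is not tame. Let $Y$ be its limit.

Since $\Vol_{\bg_i}B(p_i,1)\to\cH^n(B(p,1))\le\omega_n$, condition (T1) holds for large $i$. So (T2) fails, and in particular $B(p,1)$ is $2\delta$-flat. Every point of $\overline B(p,1/2)$ then has density greater than $1-\epsilon_n$, and is regular by the discussion above. Cover $\overline B(p,1/2)$ by finitely many balls $B(y_l,s_l/2)$ such that $s_l\le1/2$ and $B(y_l,s_l)$ is $\delta$-flat. For large $i$ the corresponding balls in $U_i$ are $\delta$-flat and tame. Hence $B(y,s)$ is $\delta_1$-flat for $y\in B(p_i,1/2)$ and $s\le\min s_l/4$. For $\min s_l/4\le s\le1/4$ the same holds by convergence to $Y$. So (T2) holds after all, which is a contradiction.
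\end{proof}

\subsection{Codimensions one and three}
By Theorem \ref{tame}, every normalized sequence is tame. The two remaining cones are excluded by topological arguments, as in \cite{CC2} and \cite{CN}.

\begin{theorem}\label{four}
If $Y$ is the limit of a normalized sequence, then $\dim\cS(Y)\le n-4$.
\end{theorem}

\begin{proof}
By (R2), it suffices to exclude the cones \eqref{cone} with $j\ge n-3$. These are the half-space and $\R^{n-3}\times C(\R P^2)$.

Suppose that the limit is a half-space in $\R^n$, with $p=0$, and fix an interior point $y$ with $|y|=1$. A partition of unity gives continuous maps $F_i:B(p_i,3)\to\R^n$ which converge to the inclusion and agree with $\Phi_i^{-1}$ on a ball of fixed radius about $\Phi_i(y)$. They are proper over the ball of radius $2$. Their mod $2$ degree is $1$ at $y$ and $0$ at $-y$, which is impossible.

Suppose that the limit is $\R^{n-3}\times C(\R P^2)$, with linear coordinates $z$ and radius $t$. Let $W$ be a relatively compact neighborhood of $\{z=0,\ t=1\}$ in the regular set. Using a partition of unity and an embedding of $W$ in a Euclidean space, choose smooth Gromov-Hausdorff approximations $\pi_i$ from the corresponding regions of $U_i$ to $W$. On each of finitely many coordinate balls, $\pi_i\circ\Phi_i$ converges uniformly to the identity, and so has degree one. Therefore, over a slightly smaller $W$, the map $\pi_i$ has mod $2$ degree one and identifies the orientation covers. Thus $\pi_i^*w_1(W)=w_1(U_i)$, where $w_1$ denotes the first Stiefel-Whitney class.

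Extend $(z,t)\circ\pi_i$ to smooth functions $(z_i,t_i)$ on $B(p_i,3)$ which converge to $(z,t)$. For generic $(a,b)$ near $(0,1)$, the surface $N_i=\{z_i=a,\ t_i=b\}$ has trivial normal bundle and maps to $\R P^2$ with odd degree. Hence $w_1(N_i)^2\ne0$. This is impossible, since $N_i$ bounds the compact manifold $\{z_i=a,\ t_i\le b\}$.
\end{proof}

\section{The original metric}\label{back}
So far we have used only \eqref{sob} and \eqref{super}. We now construct $w$, and use the $L^{n/2}$ bound to compare the distances of $g$ and $\bg$. Balls of $g$ are written $B_g$.

\subsection{Comparison of distances}
In the setting of Theorem \ref{blow}, let $U_i=B_{g_i}(p_i,R_i)$. Choose smooth functions $V_i\ge|Ric|$ on $U_i$ and numbers $\theta_i\to0$ with $\|V_i\|_{L^{n/2}}\le\theta_i^2$. By \eqref{sob}, the operator $-\Delta_{g_i}-\theta_i^{-1}V_i$ is positive on $C_c^\infty(U_i)$ for large $i$. So there is a solution $\phi_i>0$ of
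\begin{align}\label{phi}
-\Delta_{g_i}\phi_i=\theta_i^{-1}V_i\phi_i
\end{align}
on $U_i$ \cite{FS}. The function $w_i=\theta_i\log\phi_i$ satisfies \eqref{super}. This structure is preserved when a ball is normalized. Put
\[
\ell(x,s)=se^{-w_{x,s}} .
\]
Normalizing $B(x,s)$ replaces $g$ by $\ell(x,s)^{-2}g$.

\begin{lemma}\label{norm}
After multiplying $\phi_i$ by a constant, $(U_i,g_i,w_i,p_i)$ is a normalized sequence.
\end{lemma}

\begin{proof}
We omit the index $i$. Let $D$ be the supremum of the $s$ for which $B(p,s)$ has compact closure in $U$. By \eqref{bmo}, $\ell(p,2s)/\ell(p,s)=2+O(\theta)$ for $s\le D/200$. It suffices to find $s$ with $\ell(p,s)=1$ and $D/s\to\infty$. This is clear if $D=\infty$.

Otherwise some unit speed $\bg$-geodesic $\alpha:[0,D)\to U$ from $p$ leaves every compact set. Its $g$-length is at least $R$. Applying Lemma \ref{west} to a chain of balls $B(\alpha(t),(D-t)/200)$ gives
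\[
w(\alpha(t))\ge w_{p,D/200}-C\theta\log\frac{2D}{D-t} .
\]
Integrating $e^{-w}$ along $\alpha$, we get $R\le C\ell(p,D/200)$. Since $R\to\infty$, the required $s$ exists.
\end{proof}

\begin{lemma}\label{dist}
Consider any normalized sequence with $w_i=\theta_i\log\phi_i$, where $\phi_i$ solves \eqref{phi}, $\|V_i\|_{L^{n/2}}\le\theta_i^2$ and $\theta_i\to0$. Then for every $R$,
\[
\sup\{|d_{g_i}(x,y)-d_{\bg_i}(x,y)|:x,y\in B(p_i,R)\}\to0,
\]
and $B_{g_i}(p_i,R)\subset B(p_i,R+o(1))$.
\end{lemma}

\begin{proof}
By Lemma \ref{west}, $w_i\ge-o(1)$ on bounded sets, so $d_{g_i}\le d_{\bg_i}+o(1)$. For the converse, put $a(x,r)=\theta^{-1}\|V\|_{L^{n/2}(B(x,r),\,dv_g)}$. We claim that if $x\in B(p_i,R)$ and $a(x,r)\le r^{2/n}$ for all $r\le1$, then $\phi(x)\le C(R)$.

Let $A_r=r(|\nabla\phi|^2)_{x,r}^{1/2}$, and let $h$ be the harmonic replacement of $\phi$ on $B(x,r/2)$. By \eqref{phi}, H\"older's inequality and \eqref{sob},
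\[
\|\nabla(\phi-h)\|_{L^2}\le C\,a(x,r)\,\|\nabla(\chi\phi)\|_{L^2},
\]
where $\chi$ is a cutoff in $B(x,r)$. So for a fixed small $\tau$, the gradient estimate for $h$ and the Poincar\'e inequality give
\[
A_{\tau r}\le\tfrac12A_r+C_2\,a(x,r)(\phi_{x,r}+A_r),\qquad|\phi_{x,\tau r}-\phi_{x,r}|\le C_2A_r .
\]
Hence $N_r=\phi_{x,r}+2C_2A_r$ satisfies $N_{\tau r}\le(1+Ca(x,r))N_r$, and so $\phi(x)\le CN_1$.

To bound $N_1$, note that \eqref{phi} and \eqref{sob} give $\int|\nabla(\chi\phi)|^2\le2\int|\nabla\chi|^2\phi^2$. With the local Sobolev inequality, this is a reverse H\"older inequality for $\phi$. By the usual interpolation, $N_1\le C(b)\,((\phi^b)_{x,4})^{1/b}$ for every $b>0$. For small $b$ the right-hand side is at most $C(R)$, by \eqref{bmo} and the normalization. This proves the claim.

By the Vitali covering lemma, the points of $B(p_i,R)$ to which the claim does not apply are covered by balls whose radii have sum at most $5\theta_i^{n/2}$. Outside these balls $w_i\le C(R)\theta_i$. A curve in $B(p_i,R)$ whose endpoints are at $\bg_i$-distance $t$ has $\bg_i$-length at least $t-10\theta_i^{n/2}$ outside these balls. So its $g_i$-length is at least $t-o(1)$. Since $R$ is arbitrary, both assertions follow.
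\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
By Lemmas \ref{norm} and \ref{dist}, the sequences $(g_i,dv_{g_i})$ and $(\bg_i,m_i)$ have the same limit $Y$. It has the stated structure by Section \ref{eps}.

Let $x_i\to x\notin\cS(Y)$ and $\delta>0$. By Theorem \ref{tame} there is $s_0>0$ such that, for large $i$, the $\bg_i$-balls $B(y,s)$ with $y\in B(x_i,s_0)$ and $s\le s_0$ are $\delta/2$-flat. Let $y_i\in B_{g_i}(x_i,s_0/2)$ and $r_i\le s_0/2$ be arbitrary. Since $\ell(y_i,s_0)\to s_0$, there are $s_i\le s_0$ with $\ell(y_i,s_i)=r_i$. Normalize $B(y_i,s_i)$ and apply Lemma \ref{dist}. It shows that $B_{g_i}(y_i,r_i)$ is $\delta$-flat for large $i$. Hence $\liminf r_\delta(x_i)>0$.
\end{proof}

\subsection{The volume estimate}
From now on everything refers to $g$. Recall that a Sobolev inequality gives a lower bound $\Vol\,B(x,r)\ge r^n/C$ for $r\le1$ \cite[Lemma 2.2]{He}.

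\begin{proof}[Proof of Theorem \ref{local}{\em(1)} and {\em(2)}]
Fix $a$ with $n-4<a<n-2q$. We claim that there is $\lambda>0$ with the following property. If $\epsilon\le\lambda$ and $d(p,x)+r/\lambda\le2$, then $\Vol\,B(x,r)\le2\omega_nr^n$, and the set $\{r_\delta\le\lambda r\}\cap B(x,r)$ is covered by balls with centers in $B(x,r)$ and radii $r_l\in[\lambda r,r/2]$, such that $\sum r_l^a\le r^a$.

If not, take counterexamples with $\lambda_i\to0$, rescale so that $r=1$, and apply Theorem \ref{blow}. The volume bound holds for large $i$. The part of $\cS(Y)$ in the closed unit ball is compact and $\cH^a$-null. Cover it by finitely many open balls with $r_l\le1/2$ and $\sum r_l^a\le1$. Outside the corresponding balls in $M_i$, the function $r_\delta$ has a positive lower bound on the unit ball, independent of $i$. This contradiction proves the claim.

By the two volume bounds, the metric is doubling at small scales. So $B(p,1)$ is covered by a bounded number of balls of radius $\lambda/4$. Given a small $t$, apply the claim repeatedly to all balls of radius at least $t/\lambda$. We obtain a cover of $\{r_\delta\le t\}\cap B(p,1)$ by balls with radii in $[t,t/\lambda]$ and $\sum r_l^a\le C$. This set therefore has volume at most $Ct^{n-a}$, and (1) follows.

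If (2) fails, there are examples with $\epsilon_i\to0$ and $r_\delta(p_i)\to0$. Divide distances by $(\epsilon_i+r_\delta(p_i))^{1/2}$. The rescaled manifolds converge to $\R^n$, and the flatness radius at $p_i$ still tends to zero. This contradicts Theorem \ref{blow}.
\end{proof}

\section{Critical metrics and compactness}\label{crit}

\begin{lemma}\label{curv}
There are $\delta,\epsilon>0$ and $C_j$, depending on $n$, $C_S$ and the system \eqref{sys}, with the following property. Let $g$ be critical. Suppose that $B(x,r)$ has compact closure and Sobolev constant at most $C_S$, that $\|Ric\|_{L^{n/2}(B(x,r))}\le\epsilon$, and that $r_\delta(x)\ge r$. Then $|\nabla^jRm|\le C_jr^{-2-j}$ on $B(x,r/4)$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Put $K=\sum_{j\le2k}|\nabla^jRm|^{1/(j+2)}$. On a unit ball where $K$ is bounded, the lower volume bound gives harmonic charts of definite size, in which $g$ is bounded in $C^{2k+1,\alpha}$. Suppose that $g$ is bounded in $C^{l,\alpha}$, with $l\ge2k+1$. The coefficients of $\Delta^k$ and the right-hand side of \eqref{sys} are then bounded in $C^{l-2k,\alpha}$. By Schauder estimates $Ric$ is bounded in $C^{l,\alpha}$, and so $g$ is bounded in $C^{l+1,\alpha}$. Thus a bound on $K$ controls all derivatives, and it suffices to bound $(r/2-d(x,y))K(y)$ on $B(x,r/2)$.

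Suppose that this is impossible, for a fixed small $\delta$ and $\epsilon_i\to0$. Rescale so that $K=1$ at a maximum point. The metrics converge smoothly to a complete Ricci-flat manifold which is not flat, and in which all balls are $2\delta$-flat. By (R2) its volume growth is almost Euclidean. For small $\delta$ this contradicts Anderson's gap lemma \cite[Lemma 3.1]{An2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}{\em(3)}]
With $\delta$ from Lemma \ref{curv}, we have $|Rm|\le Cr_\delta^{-2}$ on $B(p,1)$. Now use parts (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The lower volume bound for balls and the bound on the total volume give Gromov-Hausdorff precompactness. Fix $\delta$ small enough for the Reifenberg theorem \cite[Theorem A.1.1]{CC2} to apply to $2\delta$-flat balls and, in case (2), for Lemma \ref{curv}. We may assume that $(1+|Ric|^{n/2})dv_{g_i}$ converges to a finite measure $\mu$ on $X$, and that the flatness radii converge uniformly to a function $r_\infty$.

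Let $0<q<2$. Apart from finitely many points, every $x\in X$ has a closed ball of $\mu$-measure less than any prescribed positive number. On the corresponding balls in $M_i$ the volume is small, so the term $\int v^2$ can be absorbed and \eqref{sob} holds with $C_S=2\Lambda$. Theorem \ref{local} therefore applies after rescaling. On a fixed ball about points $x_i\to x$, it gives $\Vol\{r_\delta\le2t\}\le Ct^{2q}$, with $C$ independent of $i$ and $t$. Since $r_\delta$ is $1$-Lipschitz, there are at most $Ct^{2q-n}$ disjoint balls of radius $t$ centered on $\{r_\infty=0\}$ near $x$. So this set has dimension at most $n-2q$. Letting $q\to2$, its dimension is at most $n-4$. The same volume estimate shows that it contains no ball near $x$.

Let $\cS$ be the union of $\{r_\infty=0\}$ with, in case (2), the finitely many atoms of $\mu$ which are too large for Lemma \ref{curv} to apply. The set $\cS$ is closed. If the length space $X$ is not a point, it has no isolated points, and $\cS$ has empty interior. Near a point of $X\setminus\cS$ all small balls are $2\delta$-flat, so $X\setminus\cS$ is a manifold. In case (2), Lemma \ref{curv} bounds all derivatives of curvature locally uniformly on $X\setminus\cS$. The Cheeger-Gromov theorem then gives smooth convergence.
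\end{proof}

\begin{proof}[Proof of Corollary \ref{ale}]
On fixed annuli, the $L^{n/2}$-norm of the Ricci tensor of $r^{-2}g$ tends to zero, and balls of a fixed small radius are $o(1)$-flat. By Theorem \ref{local}(2) and Lemma \ref{curv}, the convergence to $\R^n/\Gamma$ is smooth away from the vertex. The resulting charts on consecutive dyadic annuli differ by maps which are asymptotic to isometries of the cone. Correct them successively by these isometries, and patch them with cutoff functions. In the coordinates so obtained, $g$ is ALE of order $0$. A scalar-flat solution of \eqref{sys} with $k\le\frac n2-1$ which is ALE of order $0$ is ALE of order $n-2k$, by \cite[Theorem 1.4]{AV}.
\end{proof}

\appendix
\section{The Maz'ya-Verbitsky inequality}
We use the conventions of Section \ref{tc}. Let $B(z,t)$ be a $\theta$-ball, and put $t_j=2^{2-j}t$ and $\cI F(x)=\sum_{j\ge0}t_jF_{x,t_j}$. This is a truncated Riesz potential of order one. In Euclidean space, the second inequality below is due to Maz'ya-Verbitsky \cite{MV}.

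\begin{lemma}\label{MV}
If $v$ is Lipschitz with support in $B(z,t)$, and $F\ge0$, then
\begin{align}
\int Fv^2&\le C\int|v||\nabla v|\,\cI F,\label{A1}\\
\int v^2(\cI\rho)^2&\le C\theta^2\int|\nabla v|^2 .\label{A2}
\end{align}
\end{lemma}

\begin{proof}
We may take $t=1$. For $x\in B(z,1)$, the function $v$ vanishes on a definite fraction of $B(x,4)$. Summing the $L^1$ Poincar\'e inequality for $v^2$ over the balls $B(x,t_j)$ gives $v^2\le C\,\cI(|v||\nabla v|)$. By doubling, the kernel of $\cI$ is symmetric up to a constant factor. This proves \eqref{A1}.

We next show that for every ball $B\subset B(z,10)$,
\begin{align}\label{A3}
\int\big(\cI(\rho1_B)\big)^2\le C\theta\int_B\rho .
\end{align}
Make the manifold complete as in Section \ref{lim}. The Li-Yau lower bound for the heat kernel gives $e^{sL}F(x)\ge F_{x,t_j}/C$ for $t_j^2/4\le s\le t_j^2$. Hence
\[
\cI F\le C\int_0^\infty s^{-1/2}e^{-s}e^{sL}F\,ds=C(1-L)^{-1/2}F .
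\]
The $L^2$-norm of $(1-L)^{-1/2}(\rho1_B)$ is the supremum of $\int_B\rho h$ over all $h$ with $\|h\|_{W^{1,2}}\le1$. By the Cauchy-Schwarz inequality and \eqref{rho}, applied to a cutoff of $h$, this is at most $C(\theta\int_B\rho)^{1/2}$. So \eqref{A3} holds.

Put $P=\cI\rho$, fix $x\in B(z,1)$, and let $a_l=t_l\,\rho_{x,2t_l}$. By \eqref{bmo}, $a_l\le C\theta/t_l$ and $\sum_la_l\le P(x)+C\theta$. On $B(x,t_j)$ we have
\[
P\le\cI(\rho1_{B(x,2t_j)})+C\sum_{l<j}a_l .
\]
By \eqref{A3}, $t_j(P^2)_{x,t_j}\le C\theta a_j+Ct_j\big(\sum_{l<j}a_l\big)^2$. Summing over $j$,
\[
\cI(P^2)(x)\le C\theta\sum_ja_j+C\sum_{l'\le l}t_la_la_{l'}\le C\theta\sum_la_l\le C\theta P(x)+C\theta^2 .
\]
Now \eqref{A1} with $F=P^2$ and the Friedrichs inequality give
\[
\|vP\|_{L^2}^2\le C\theta\|vP\|_{L^2}\|\nabla v\|_{L^2}+C\theta^2\|\nabla v\|_{L^2}^2 ,
\]
which implies \eqref{A2}.
\end{proof}

\end{document}
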